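\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Hh}{\mathbf H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}

\title{Proportions of Cyclic Matrices and the Distribution of Word Values
in Finite Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

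\begin{document}
\maketitle

\begin{abstract}
Algorithms such as the {\sc Cyclic Meataxe} are analysed using the proportion
of cyclic matrices among all elements of a group or algebra, but the elements
they examine are built from words in the generators. Let $w$ be a non-trivial
word that is not a proper power, and fix a prime power $q$. We prove that the
value of $w$ at independent random elements of $\SL(n,q)$ is uniformly
distributed, up to an error in total variation that is exponentially small in
$n$. In particular almost every element of $\SL(n,q)$ is a value of $w$, and a
random value is cyclic with limiting probability $(1-q^{-5})/(1+q^{-3})$, the
constant of Wall and Fulman. We deduce a similar theorem for maximal reducible
matrix groups. The proof combines the polynomial Freiman--Ruzsa theorem with
a rigidity property of the fibres of the word map.
\end{abstract}

\tableofcontents

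\section{Introduction}

A square matrix over a finite field $\F_q$ is \emph{cyclic} if its minimal and
characteristic polynomials coincide. Neumann and Praeger
\cite{NPcyclic,NPmeataxe} showed that such matrices are plentiful, and based a
version of the {\sc Meataxe} on them. Wall \cite{Wall} and Fulman \cite{Ful}
proved that their proportion in $\GL(n,q)$ tends to
\begin{equation}\label{wall}
 \frac{1-q^{-5}}{1+q^{-3}}
\end{equation}
as $n\to\infty$, and Wall showed that the convergence is exponentially fast.
Brown, Praeger and Giudici \cite{BPG} studied the proportion $c_{\GL,r}(n)$ of
cyclic matrices in the stabiliser of an $r$-dimensional subspace, and found
that its limit is $1-q^{-2}+O(q^{-3})$.

These results, like most estimates used in matrix group computation, concern a
uniformly distributed element. An algorithm has only a list of generators, and
it forms new group elements as words in them. It is therefore natural to ask
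which of these estimates hold for the value of a given word at random
generators. Our main result shows that in large dimension they all do, unless
the word is a proper power. Distances between distributions are measured in
total variation.

\begin{theorem}\label{main}
Let $w\ne1$ be an element of the free group of rank $d$ that is not a proper
power, and let $q$ be a prime power. There are $C,c>0$ with the following
property for all $n$. Let $g_1,\dots,g_d$ be independent, each uniformly
distributed on a coset of $\SL(n,q)$ in $\GL(n,q)$. Then the distribution of
$w(g_1,\dots,g_d)$ is within $Ce^{-cn}$ of the uniform distribution on the
coset that contains it.
\end{theorem}

Every non-trivial word has the form $w^m$ with $w$ as above. Thus
Theorem~\ref{main} determines the asymptotic distribution of every word: it is
that of the $m$th power of a uniform element. The exponential rate is best
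possible in general. Indeed, by Frobenius' formula an irreducible character
$\chi$ has mean $1/\chi(1)$ on a random commutator, and $\SL(n,q)$ has a
non-trivial irreducible character of degree less than $q^n$.

\begin{corollary}\label{cyc}
In the situation of Theorem~\ref{main} there is $c>0$ such that
\begin{enumerate}
\item[(1)] $w(g_1,\dots,g_d)$ is cyclic with probability
 $(1-q^{-5})/(1+q^{-3})+O(e^{-cn})$;
\item[(2)] its characteristic polynomial is irreducible with probability
 $1/n+O(e^{-cn})$;
\item[(3)] the proportion of elements of $\SL(n,q)$ that are values of $w$ on
 $\SL(n,q)$ is $1-O(e^{-cn})$.
\end{enumerate}
\end{corollary}

For maximal reducible groups we obtain the following. Let $\Delta_w$ be the
subgroup of $\F_q^*$ consisting of the values of $w$ on $\F_q^*$.

\begin{theorem}\label{parabolic}
Let $w$ and $q$ be as in Theorem~\ref{main}. There are $C,c>0$ such that the
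following holds whenever $U$ is a subspace of $V=\F_q^n$ of dimension $r$, with
$1\le r\le cn$. If $g_1,\dots,g_d$ are independent uniform elements of the
stabiliser $\GL(V)_U$, then $w(g_1,\dots,g_d)$ is within $Ce^{-cr}$ of a
uniform element of the subgroup of $\GL(V)_U$ in which the determinants on $U$
and on $V/U$ lie in $\Delta_w$. In particular, if $\Delta_w=\F_q^*$ then it is
cyclic with probability $c_{\GL,r}(n)+O(e^{-cr})$.
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{sec:limit}, and
Corollary~\ref{cyc} and Theorem~\ref{parabolic} in Section~\ref{sec:cyc}. The
field is fixed throughout. We make no claim of uniformity in $q$, and since the
proof uses compactness it gives no explicit constants.

Almost uniform distribution on finite simple groups was proved for the
commutator by Garion and Shalev \cite{GS}, and for products of two non-trivial
words in disjoint variables by Larsen, Shalev and Tiep \cite{LST}. Much less
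was known for general words, even about the size of the image. Larsen \cite{La}
showed that a non-trivial word takes at least $|G|^{1-o(1)}$ values on a finite
simple group $G$. Larsen and Shalev \cite{LS} obtained a proportion inversely
proportional to the rank for groups of Lie type other than the linear and
unitary groups. For those two families Nikolov and Pyber \cite{NiP} gave a lower
bound that decays exponentially with the rank. The closest result to ours is due
to Ernst-West, Puder and Seidel \cite{EPS}. They showed that for a non-power
word in $\GL(n,q)$ the expected number of fixed vectors, and similar counts
involving boundedly many vectors, have the same limits as for a uniform element.
Such counts do not detect the large factors of the characteristic polynomial.
Fulman \cite{Fsurvey} asked more generally which conjugacy class statistics
persist for non-uniform matrices; see \cite{LMN,Shen} for matrices with
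independent entries.

Our approach is to multiply $g_1$ by a random transvection. This multiplies the
value $W$ of the word by several correlated transvections. We show that, given
$W$, their centres and axes are independent apart from finitely many bilinear
equations. It follows that the distribution of $W$ is almost invariant under a
single transvection, and hence under $\SL(n,q)$. The centres and axes together
form a uniform point of a random subspace. Section~\ref{sec:sub} gives a general
criterion for such a point to be equidistributed, using the work of Gowers,
Green, Manners and Tao \cite{GGMT1,GGMT2}. To apply it we must show, roughly,
that $W$ does not determine the action of its proper subwords on any large
subspace. This is done in Sections~\ref{sec:fib} and~\ref{sec:rel}.

Several of our tools adapt earlier ideas. Exposing the trajectories of vectors
is the method of \cite{EJ,EPS}. Our use of stackings follows Louder and Wilton
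\cite{LW}; see Shomrat \cite{Sho} for their use in free group algebras.
Conditioning on samples to produce near independence is the `pinning' argument
of \cite{Mo,RT}. Finally, Proposition~\ref{linear} is similar in spirit to a
theorem on free group factors studied by Hayes \cite{Ha}, although the proofs
are different.

\section{Preliminary Results}

Throughout, $p$ is the characteristic of $\F_q$, $V=\F_q^n$ is the space of
column vectors, and $G=\GL(n,q)$. The group $G$ also acts on the space $V^*$ of
row vectors, by $g\cdot e=eg^{-1}$. Implied constants may depend on $w$ and $q$,
and $n$ is assumed large.

For $W\in G$, a \emph{chain} of length $m\geq1$ is a sequence
$z,Wz,\dots,W^{m-1}z$. For a subspace $Z$ we put $\partial Z=\dim(Z+WZ)/Z$,
the matrix $W$ being clear from the context. The increments of
$\dim(Z+WZ+\dots+W^mZ)$ are non-increasing in $m$, so each is at most
$\partial Z$.

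\subsection{Words}

Let $F$ be free on $\xi_1,\dots,\xi_d$. The distribution of $w(g)$, where
$g=(g_1,\dots,g_d)$, is invariant under conjugation by $G$. So we may conjugate
$w$, and also permute or invert the generators, and assume that
\[
 w=a_l\cdots a_2a_1 \quad\text{is cyclically reduced and}\quad a_1=\xi_1 .
\]
Put $v_j=a_j\cdots a_1$, with $v_0=1$. Unless otherwise stated, the subscript of
$v_j$ runs over $0\le j<l$. When $g$ is understood we write $W=w(g)$, and $v_j$
for $v_j(g)$. Put $\epsilon_j=1$ if $a_{j+1}=\xi_1$, $\epsilon_j=-1$ if $j\ge1$
and $a_j=\xi_1^{-1}$, and $\epsilon_j=0$ otherwise. Thus $\epsilon_0=1$. For
$\tau\in G$ let $g^\tau=(g_1\tau,g_2,\dots,g_d)$. Then
\begin{equation}\label{perturb}
 w(g^\tau)=W\,(v_{l-1}^{-1}\tau^{\epsilon_{l-1}}v_{l-1})\cdots
 (v_1^{-1}\tau^{\epsilon_1}v_1)\,\tau ,
\end{equation}
and $v_j(g^\tau)$ is $v_j$ times a final segment of the product following $W$.
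We also define
\[
 R_g=\Big\{(z_j)\in V^l:\ \sum_jv_jz_j=0\Big\}.
\]

Choose a bi-invariant order on $F$ with $w>1$, and let $\D$ be the
Malcev--Neumann division ring of formal series on $F$ over $\F_q$ with
well-ordered support. It contains $\F_q[F]$ and the Laurent series field
$\F_q((w))$. Let $\cN$ be the $\F_q$-space of $l\times l$ matrices $(c_{ij})$
over $\F_q(t)$ such that
\[
 \sum_{i,j}v_i\,c_{ij}(w)\,v_j^{-1}=0\quad\text{in }\D .
\]

\begin{lemma}\label{words}
$(1)$ The words $w^av_j^{-1}$, for $a\in\mathbb Z$ and $0\le j<l$, are distinct.

$(2)$ If $(c_{ij})\in\cN$ then each $c_{ij}$ lies in the span of $t^{-1},1,t$,
and each $c_{ii}$ is constant. In particular $\cN$ is finite.
\end{lemma}

\begin{proof}
Label the edges of the line $\mathbb Z$ periodically by $a_1,\dots,a_l$. Then
$v_iw^av_j^{-1}$ is the label of the path from $j$ to $i+al$, and has reduced
length $|i+al-j|$. It is trivial only if $i=j$ and $a=0$, which gives (1).

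The $2l$ cyclic rotations of $w$ and $w^{-1}$ are distinct, because $w$ is not
a proper power and is not conjugate to its inverse. So a label of length at
least $l$ determines $(i,j,a)$. On expanding $c_{ij}$ as a Laurent series, we
see that its coefficient of $t^a$ vanishes whenever $|i+al-j|\ge l$. This
gives (2).
\end{proof}

\subsection{Trajectories}

A \emph{forest with $t$ roots} is a finite set of pairs $(u,i)$, with $u\in F$
and $1\le i\le t$, that contains each $(1,i)$ and is closed under deleting the
leftmost letter of $u$. There is a $\xi_k$-edge with source $(u,i)$ and target
$(\xi_ku,i)$ whenever both are present. Given $g\in G^d$ and $z\in V^t$, label
$(u,i)$ by $u(g)z_i$. Let $Y$ be the span of all the labels, let $D_k$ be the
span of the labels of the sources of $\xi_k$-edges, and put
\begin{equation}\label{coin}
 r(g,z)=t+\sum_k\dim D_k-\dim Y .
\end{equation}

\begin{lemma}\label{query}
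$(1)$ The linear relations among the labels, regarded as elements of
$\F_q[F]^t$, lie in a left submodule generated by $r(g,z)$ elements.

$(2)$ If the forest has $N<n$ vertices, $r_0$ is a positive integer and $g$ is
uniform in $G^d$, then the expected number of $z\in V^t$ with $r(g,z)\ge r_0$ is
at most $q^{tn}(2Nq^{N-n})^{r_0}$.
\end{lemma}

\begin{proof}
Reveal the labels one at a time, each after its parent. Call a step
\emph{forced} if it applies some $g_k^{\pm1}$ to a vector in the subspace on
which that map is already known. All other steps, including the roots, are
\emph{free}. A \emph{coincidence} is a free step whose label lies in the span of
the earlier labels. There are $t+\sum_k\dim D_k$ free steps, and forced steps do
not enlarge the span. Hence $r(g,z)$ is the number of coincidences.

Each coincidence gives one new relation. The new relation at a forced step is
$\xi_k^{\pm1}$ times an earlier relation. This proves (1). For (2), let $z$ be
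uniform as well. Given the past, the label at a free step is uniform either on
$V$ or on the complement of a subspace of dimension less than $N$. So the step
is a coincidence with probability at most $2q^{N-n}$.
\end{proof}

Put $\theta=1/(4l(l+1))$, and let $C_0$ be a sufficiently large constant.

\begin{definition}
A tuple $g\in G^d$ is \emph{good} if the following hold for its action on $V$,
and likewise for its action on $V^*$.
\begin{enumerate}
\item[(G1)] Let $1\le D\le n$ and $k\le l+1$. Suppose that a $k\times k$ matrix
has entries in the $\F_q$-span of the words $v_iw^av_j^{-1}$, $0\le a\le D$, and
is invertible over $\D$. Then its value at $g$, acting on $V^k$, has nullity at
most $C_0\sqrt{nD}$.
\item[(G2)] Let $Z$ be spanned by $t$ chains of total length at most $\theta n$.
Then $\dim(R_g\cap Z^l)\le(2l+1)t$. If moreover $t\le l$ and $WZ=Z$, then
$R_g\cap Z^l=0$.
\end{enumerate}
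\end{definition}

Goodness is invariant under simultaneous conjugation.

\begin{lemma}\label{good}
A uniform $g\in G^d$ is good with probability $1-O(e^{-cn})$, for some $c>0$.
\end{lemma}

\begin{proof}
By symmetry we need only consider $V$. For (G1), fix a matrix and put
$u=\lceil\sqrt{n/D}\rceil$. That $u$ given elements of $V^k$ lie in the kernel
is expressed by $ku$ relations, left independent over $\D$, on a forest with
$ku$ roots and $N=O(\sqrt{nD})$ vertices. We may assume $N<n$, as otherwise the
bound is trivial for large $C_0$. By Lemma~\ref{query}(1) the relations force
$r\ge ku$, so $\E|\ker|^u\le(2Nq^N)^{ku}=q^{O(n)}$. By Markov's inequality the
bound fails with probability at most $q^{O(n)-C_0n}$. There are $q^{O(n)}$
matrices, so it suffices to take $C_0$ large.

For (G2), use the forest of $t$ paths obtained by following $w^{m_i}$ from
$z_i$, where $z_i$ and $m_i$ are the first vector and the length of the $i$th
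chain. It has at most $n/(4l)$ vertices. By Lemma~\ref{query}(2), the
probability that $r\ge(1+1/l)t$ for some choice of the $z_i$ and $m_i$ is at
most $(4n^3q^{-n/(2l)})^t$. Summing over $t$, we may assume that $r-t<t/l$ for
all choices. Since $\partial Z\le t$, both parts of (G2) now follow from the
inequality
\begin{equation}\label{stack}
 \dim R\le l\,(r-t+2\,\partial Z),\qquad\text{where } R=R_g\cap Z^l .
\end{equation}

To prove it, consider the cycle with vertex set $\mathbb Z/l$ whose $j$th edge,
$1\le j\le l$, joins $j-1$ to $j$. This is a $\xi_k$-edge with source $j-1$ if
$a_j=\xi_k$, and with source $j$ if $a_j=\xi_k^{-1}$. Louder and Wilton
\cite{LW} proved that, as $w$ is not a proper power, this loop has a stacking.
That is, the vertices have a total order such that, for each $k$, the
$\xi_k$-edges are ordered in the same way by their sources as by their targets.

Put $Z_j=Z$ for $j<l$ and $Z_l=Z\cap W^{-1}Z$. Let $R_k$ be the kernel of the
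map $\bigoplus Z_j\to V$, the sum being over the $\xi_k$-edges, that applies
$v_{j-1}$ to $Z_j$ if $a_j=\xi_k$, and applies $v_j$ otherwise (here $v_l=W$).
Its image lies in $D_k$. Also $\dim Y\le l\dim Z-\dim R+\partial Z$. So
\eqref{coin} gives
\[
 r-t\ge\dim R-\sum_k\dim R_k-2\,\partial Z .
\]
Filter $R$ by the highest vertex at which an element has a non-zero component,
and let $n_j$ be the dimension of the graded piece at $j$. Filter each $R_k$ in
the same way by edges. The space $R_k$ embeds in $R$ by placing each component
at the source of its edge, and also, on applying $g_k$, by placing it at the
target. (A component $z\in Z_l$ is placed at vertex $l=0$ as $Wz$.) Both
embeddings respect the orders, so the graded piece at the $j$th edge has
dimension at most $\min(n_{j-1},n_j)$. At the lowest vertex $n_j=0$, because
$v_j$ is injective. Going round the cycle, we obtain
\[
 \dim R-\sum_k\dim R_k\ge\sum_j\big(n_j-\min(n_{j-1},n_j)\big)\ge\max_jn_j
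 \ge\frac{\dim R}{l}.
\]
This proves \eqref{stack}.
\end{proof}

\begin{corollary}\label{chains}
Let $g$ be good. Then every subspace $Z$ has a basis consisting of at most
$\partial Z+C_0\sqrt n$ chains, and at most $q^{C_0n^{3/2}}$ matrices commute
with $W$.
\end{corollary}

\begin{proof}
By (G1), $f(W)$ has nullity at most $C_0\sqrt{n\deg f}$ for each polynomial
$f\neq0$. So $W$ has at most $C_0\sqrt n$ invariant factors, which gives the
second assertion. By Kronecker's canonical form \cite[Chapter XII]{Ga} for the
pencil formed by the inclusion and $W$, as maps $Z\cap W^{-1}Z\to Z$, the space
$Z$ is the direct sum of the spans of $\partial Z$ chains and a $W$-invariant
subspace. The latter is a direct sum of at most $C_0\sqrt n$ cyclic subspaces.
\end{proof}

\subsection{Perturbations of Small Rank}

\begin{lemma}\label{generic}
Let $\mathcal L$ be a $t$-dimensional space of linear maps defined on a space
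$P$, with all non-zero members of rank at least $st+t+b$. If $x_1,\dots,x_s$ are
independent and uniform in $P$, then $\dim\sum_i\mathcal Lx_i\ge(s-k)t$ except
with probability at most $2^sq^{-kb}$. If $b>0$ then some choice of the $x_i$
gives dimension $st$.
\end{lemma}

\begin{proof}
Given $x_1,\dots,x_{i-1}$, a non-zero member of $\mathcal L$ maps $x_i$ into
$\sum_{j<i}\mathcal Lx_j$ with probability at most $q^{-t-b}$. So $x_i$ fails to
add $t$ dimensions with conditional probability at most $q^{-b}$.
\end{proof}

The next lemma says that a generic perturbation of small rank cannot be undone
by a conjugation that is close to the identity on a given subspace.

\begin{lemma}\label{far}
Let $g\in G^d$, let $X$ and $E$ be $n\times s$ and $s\times n$ matrices with
$EX=0$, and let $W'=w(g^{1+XE})$. Let $Z\le V$, and suppose that
\begin{enumerate}
\item[(i)] the columns of the $W^av_j^{-1}X$, $0\le a<m$, span at least
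$(s-k)lm$ dimensions;
\item[(ii)] the rows of the $EW^a$, $0\le a<m$, restricted to $Z$, span at least
$(s-k)m$ dimensions.
\end{enumerate}
If $hW=W'h$, then $2\rk\big((h-1)|_Z\big)\ge m\big(s-(2l+1)k-2\,\partial Z\big)$.
\end{lemma}

\begin{proof}
Let $\Phi=Z\cap\ker(h-1)$, of codimension $\delta$ in $Z$, and let $D=W'-W$. By
\eqref{perturb}, for each $u\in V$ we have
\begin{equation}\label{Dform}
 Du=W\sum_jv_j^{-1}Xc_j\quad\text{for some }c_j\in\F_q^s\text{ with }c_0=Eu .
\end{equation}
So $\im D\le C:=W\sum_jv_j^{-1}\im X$. The space $C_i=\sum_{a<i}W^aC$ is
therefore unchanged when $W$ is replaced by $W'$. Put
$\Phi_i=\sum_{a\le i}W^a\Phi$. For $u\in\Phi$,
\[
 (h-1)W^iu=(W'^i-W^i)u=\sum_{a<i}W'^aDW^{i-1-a}u\ \in\ W'^{\,i-1}Du+C_{i-1}.
\]
Thus $h-1$ maps $\Phi_i/\Phi_{i-1}$ onto the image of $D\Phi$ under the
surjection $W'^{\,i-1}\colon C\to C_i/C_{i-1}$. Hence
$\dim D\Phi\le\dim\Phi_i/\Phi_{i-1}+ls-\dim C_i/C_{i-1}$. Summing over
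$1\le i\le m$ and using (i) gives
\[
 m\dim D\Phi\le\delta+m\,\partial Z+klm .
\]
By (i) again, the map $(c_j)\mapsto\sum v_j^{-1}Xc_j$ has nullity at most $kl$.
So by \eqref{Dform} the space $\Phi'=\{u\in\Phi:Du=0,\ Eu=0,\ Wu\in Z\}$ has
codimension at most $\delta/m+2kl+2\,\partial Z$ in $\Phi$. For $u\in\Phi'$ we
have $hWu=W'u=Wu$, so $W\Phi'\le\Phi$. It follows that
$\bigcap_{a<m}W^{-a}\Phi'$ has codimension at most $2\delta+2m(kl+\partial Z)$
in $Z$. It is annihilated by each $EW^a$, so by (ii) this codimension is at
least $(s-k)m$.
\end{proof}

\section{Random Subspaces}\label{sec:sub}

In this section $\A=\F_p^N$, with $p$ fixed and $N$ large. We identify $\A$ with
its dual by a non-degenerate symmetric bilinear form $\langle\,,\rangle$, and a
linear map $B$ on $\A$ with the form $B(h,y)=\langle Bh,y\rangle$. We write
$B_Q(h,y)=Q(h+y)-Q(h)-Q(y)$ for a quadratic form $Q$, $\psi(a)=e^{2\pi ia/p}$,
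and $\E_Uf$ for the mean of $f$ on $U$.

\subsection{The Work of Gowers, Green, Manners and Tao}

Entropy $\Hh$ and mutual information $\mathbf I$ are taken to base $p$. The
Ruzsa distance between $\A$-valued random variables is
$d[X;Y]=\Hh(X'-Y')-\frac12\Hh(X)-\frac12\Hh(Y)$, where $X',Y'$ are independent
copies. In this notation a subspace stands for its uniform distribution. We use
the following known results.

\begin{theorem}\label{pfr}
\begin{enumerate}
\item[(1)] For any $X,Y$ there is a subspace $U$ with $d[X;U]=O(d[X;Y])$.
\item[(2)] If $|\Gamma+\Gamma|\le K|\Gamma|$, then $\Gamma$ is covered by
$(2K)^{O(1)}$ cosets of a subspace of size at most $|\Gamma|$.
\item[(3)] For jointly distributed $X,Y$, the distance between their conditional
distributions given $X+Y$ has mean at most
$3\,\mathbf I(X:Y)+2\Hh(X+Y)-\Hh(X)-\Hh(Y)$.
\item[(4)] If $a+b=a'+b'$ has at least $|\Gamma|^3/K$ solutions in $\Gamma$,
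then $\Gamma$ has a subset $\Gamma'$ with $|\Gamma'|\ge(2K)^{-O(1)}|\Gamma|$ and
$|\Gamma'+\Gamma'|\le(2K)^{O(1)}|\Gamma'|$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are the polynomial Freiman--Ruzsa theorem
\cite[Theorems 1.3 and 1.1]{GGMT2}. Parts (3) and (4) are forms of the
Balog--Szemer\'edi--Gowers theorem; see \cite[Appendix A]{GGMT1} and \cite{TV}.

For $S\colon\A\to[-1,1]$ put
$\widehat S_h(\ell)=\E_{y\in\A}S(y)S(y+h)\psi(-\langle\ell,y\rangle)$. The
following lemma repeats the standard steps of the inverse theorem for the $U^3$
norm \cite{Go,GT}.

\begin{lemma}\label{cover}
Let $0<\kappa\le\frac12$. There are a subset of $\A$ of density at most
$\kappa$, and $\kappa^{-O(1)}$ affine maps $h\mapsto Bh+b$ with $B$ symmetric,
such that if $h$ lies outside the subset and $|\widehat S_h(\ell)|\ge\kappa$,
then one of the maps sends $h$ to $\ell$.
\end{lemma}

\begin{proof}
By Parseval's identity there are at most $\kappa^{-2}|\A|$ pairs $(h,\ell)$ with
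$|\widehat S_h(\ell)|\ge\kappa$. We cover them greedily. It suffices to show
that if $|\widehat S_h(\phi(h))|\ge\kappa$ on a set of density at least
$\kappa$, then $\phi$ agrees with a map of the stated form on a subset of
density $\kappa^{O(1)}$.

Choose $b_h$, of modulus $1$ on the set and zero elsewhere, so that
\begin{equation}\label{corr}
 \E_{y,h}\,b_hS(y)S(y+h)\psi(-\langle\phi(h),y\rangle)\ge\kappa^2 .
\end{equation}
Apply the Cauchy--Schwarz inequality in $y$ and in $y+h$, and then average over
a common translation of the four resulting variables. This shows that the graph
of $\phi$ contains at least $\kappa^8|\A|^3$ additive quadruples. By
Theorem~\ref{pfr}(4) and (2), some coset of a subspace $\Theta\le\A^2$ with
$|\Theta|\le|\A|$ contains $\kappa^{O(1)}|\A|$ points of the graph. Then
$|\Theta\cap(0\times\A)|\le\kappa^{-O(1)}$, and the coset is covered by that
many graphs of affine maps. So $\phi(h)=Bh+b$ on a subset of density
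$\kappa^{O(1)}$.

Now write down \eqref{corr} for this subset. Apply the Cauchy--Schwarz
inequality in $y$, giving variables $h,h'$, then substitute $y=z-h-h'$ and fix a
suitable $z$. We obtain
\[
 \big|\E_{h,h'}\,b'(h)b''(h')\psi\big(B(h,h')-B(h',h)\big)\big|\ge\kappa^{O(1)}
\]
with $|b'|,|b''|\le1$. Hence the alternating form $B-B^T$ has rank
$O(\log(1/\kappa))$. Write it as $B_1-B_1^T$, where $B_1$ has half this rank.
Then $B-B_1$ is symmetric, and we pass to a further subset on which $B_1h$ is
constant.
\end{proof}

\subsection{An Equidistribution Criterion}

\begin{lemma}\label{container}
For each $\delta>0$ there is $c>0$ such that, for large $N$ and any
$f\colon\A\to[0,1]$, there is a family of at most $p^{\delta N^2}$ subspaces $U$
with $\E_Uf\ge p^{-\delta N}$ that has the following property: every subspace
$\Lambda$ with $\E_\Lambda f\ge p^{-cN}$ lies in a member of the family.
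\end{lemma}

\begin{proof}
First let $f$ be the indicator function of a set $S$, and consider only
subspaces $\Lambda\subseteq S$. We show that, for any non-empty collection of
these, some $U$ with $\E_Uf\ge p^{-\delta N}$ contains a proportion
$p^{-\delta N^2/2}$ of the collection. As there are at most $p^{N^2}$ subspaces,
a greedy choice then gives the family.

Choose $\Lambda$ uniformly from the collection, and then $Y_1,Y_2,\dots$
independently and uniformly from $\Lambda$. The numbers
$\Hh(Y_{t+1}\mid Y_1,\dots,Y_t)$ are non-increasing and lie in $[0,N]$. So,
given $\varepsilon>0$, there is $t\le1/\varepsilon$ such that
\[
 \mathbf I(Y:Y'\mid Y_1,\dots,Y_t)\le\varepsilon N,
 \qquad Y=Y_{t+1},\quad Y'=Y_{t+2}.
\]
Given $Y_1,\dots,Y_t$, the variables $Y$, $Y'$ and $Y+Y'$ have the same
distribution. By Theorem~\ref{pfr}(3) and Markov's inequality, there is a value
of $(Y_1,\dots,Y_t,Y+Y')$, of probability at least $\frac14p^{-(t+1)N}$, given
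which $d[Y;Y']\le6\varepsilon N$. Condition on this value. Given $\Lambda$, the
vector $Y$ is still uniform on $\Lambda$.

By Theorem~\ref{pfr}(1) there is $U_0$ with $d[Y;U_0]=O(\varepsilon N)$. If
$\bar Y$ is the image of $Y$ in $\A/U_0$, then
\[
 2d[Y;U_0]=\Hh(\bar Y)+\big(\dim U_0-\Hh(Y\mid\bar Y)\big),
\]
and both terms are non-negative. The bound on the second shows that $S$ has
density $p^{-O(\varepsilon N)}$ in some coset $y_0+U_0$. The first is at least
$\Hh(\bar Y\mid\Lambda)=\E\dim(\Lambda+U_0)/U_0$. So with probability at least
$\frac12$ the space $U=U_0+\Lambda+\langle y_0\rangle$ satisfies
$\dim U/U_0=O(\varepsilon N)$. There are $p^{O(\varepsilon N^2)}$ such spaces,
and $S$ has density $p^{-O(\varepsilon N)}$ in each. For small $\varepsilon$ the
most likely one is as required.

In general let $S=\{f\ge\frac12p^{-cN}\}$. If $\E_\Lambda f\ge p^{-cN}$, then
$S$ has density at least $\frac12p^{-cN}$ in $\Lambda$. Adjoining a random
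translate to a subset of $\Lambda$ squares the density of its complement, on
average. So $\Lambda\subseteq S+H$ for some $H\le\Lambda$ of dimension $O(cN)$.
Apply the first part, with $\delta/2$, to each of the $p^{O(cN^2)}$ sets $S+H$,
and keep those $U$ that contain $H$. They satisfy
$\E_Uf\ge p^{-\delta N/2-O(cN)}$, and we take $c$ small.
\end{proof}

\begin{theorem}\label{criterion}
For a sequence of $N\to\infty$, let $\Lambda$ be a random subspace of $\A$, and
let $\cQ$ be a non-random space of quadratic forms, of bounded size, that always
vanish on $\Lambda$. Suppose that there are $c_1,c_2>0$ such that the following
hold.
\begin{enumerate}
\item[(a)] For each $\beta>0$ there is $\rho(\beta)>0$ such that, for large $N$,
$\Pp(\Lambda\le U)\le p^{-\rho(\beta)N^2}$ for all $U$ of codimension at least
$\beta N$.
\item[(b)] $\Pp(\ell\in\Lambda^\perp)\le p^{-c_1N}$ for all $\ell\ne0$, and
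$\rk B_Q\ge c_1N$ for all non-zero $Q\in\cQ$.
\item[(c)] If $B$ is symmetric and $\rk(B-B_Q)>c_1N/2$ for all $Q\in\cQ$, then
$\Pp(\rk B|_{\Lambda\times\Lambda}\le c_2N)\le p^{-c_2N}$.
\end{enumerate}
Then for some $c>0$ a uniform point of $\Lambda$ is distributed within
$O(p^{-cN})$ of a uniform point of the common zero set $\cV$ of $\cQ$.
\end{theorem}

\begin{proof}
Call a quantity \emph{small} if it is $O(p^{-cN})$ for some $c>0$. Let
$S\colon\A\to[-1,1]$ be supported on $\cV$, with mean zero. We must show that
$\E\,\E_\Lambda S$ is small, uniformly in $S$. Let $h$ be a uniform point of
$\Lambda$.

\medskip\noindent\textbf{Step 1.} \emph{For fixed $\sigma>0$, the probability
that $h$ lies in a given set of density at most $p^{-\sigma N}$ is small.}
Apply Lemma~\ref{container} to the indicator function, with
$\delta=\frac12\min(\sigma,\rho(\sigma/2))$. Every member of the family has
codimension at least $\sigma N/2$. By (a), the probability that one of them
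contains $\Lambda$ is small.

\medskip\noindent\textbf{Step 2.} Fix $b$ and a symmetric $B$, and consider the
event that $Bh+b$ lies in $\Lambda^\perp$ but is not of the form $B_Qh$. If
$\rk(B-B_Q)\le c_1N/2$ for some $Q$, this event requires $\Lambda^\perp$ to
contain a non-zero element of $b+\im(B-B_Q)$. By (b) it has probability at most
$p^{-c_1N/2}$. Otherwise, by (c), it has probability at most $2p^{-c_2N}$.

Put $\kappa=p^{-\sigma N}$. Call $h$ \emph{regular} if the vectors $B_Qh$,
$Q\in\cQ$, are distinct, and $|\widehat S_h(\ell)|<\kappa$ for all other
$\ell\in\Lambda^\perp$. If $\sigma>0$ is small enough in terms of $c_1$ and
$c_2$, we may sum the above bound over the maps of Lemma~\ref{cover}. By Step 1
and (b), the probability that $h$ is irregular is then small.

\medskip\noindent\textbf{Step 3.} Let $\rho=\rho(\sigma/2)$ and
$m=\lfloor\frac14N\min(\rho,\sigma/|\cQ|)\rfloor$. Let $H$ be spanned by $m$
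independent uniform points of $\Lambda$, and put
$H'=\bigcap_Q(B_QH)^\perp\ge\Lambda$. Define
\[
 f_H(y)=\Big(\E_{h\in H}S(y+h)\Big)^2\ \text{ for }y\in H',
 \qquad f_H(y)=0\ \text{ otherwise}.
\]
By the Cauchy--Schwarz inequality $(\E_\Lambda S)^2\le\E_\Lambda f_H$.

Suppose that $U\ge\Lambda$ has codimension at most $\sigma N/2$. Then
$U'=U\cap H'$ contains $\Lambda$ and has codimension at most $3\sigma N/4$, and
\[
 \E_Uf_H\le\E_{U'}f_H=\E_{h\in H}\,\E_{y\in U'}S(y)S(y+h)
 =\E_{h\in H}\sum_{\ell\perp U'}\widehat S_h(\ell).
\]
The inner sum is at most $1$, and it includes the terms $\ell=B_Qh$. Each of
these terms equals $\widehat S_h(0)$, because $B_Q(h,y)=0$ whenever
$h,y,y+h\in\cV$. So, if $\iota$ is the proportion of irregular points in $H$,
\begin{equation}\label{J}
 \E_Uf_H\le J:=|\cQ|\,\E_{h\in H}\widehat S_h(0)+p^{-\sigma N/4}+(|\cQ|+1)\iota .
\end{equation}
Here $\E_{h\in H}\widehat S_h(0)=\sum_{\ell\perp H}|\widehat S(\ell)|^2\ge0$,
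where $\widehat S$ is the Fourier transform of $S$. As $\widehat S(0)=0$, its
mean is at most $p^{-c_1N}+p^{-m}$ by (b). A non-trivial linear combination of
the $m$ points is uniform in $\Lambda$, so $\E\iota$ is small by Step 2. Thus
$J\ge0$ and $\E J\le p^{-c_3N}$ for some $c_3>0$.

Finally apply Lemma~\ref{container} to every $f_H$, with
$\delta=\min(c_3/2,\rho/4)$. Altogether this gives at most $p^{\rho N^2/2}$
subspaces. By (a), the probability that $\Lambda$ lies in one of codimension
greater than $\sigma N/2$ is small. Outside this event,
$\E_\Lambda f_H\ge p^{-cN}$ implies $J\ge p^{-\delta N}$ by \eqref{J}, and this
has probability at most $p^{-c_3N/2}$. Hence $\E\,\E_\Lambda f_H$ is small.
\end{proof}

\section{Word Values in Linear Groups}

\subsection{Large Subsets of Fibres}\label{sec:fib}

In this subsection and the next, all objects depend on $n$, which tends to
infinity along a sequence that we refine whenever convenient. For linear maps,
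$A\approx B$ means $\rk(A-B)=o(n)$; for tuples this is required of each entry.
For subspaces, $A\lesssim B$ means $\dim(A+B)/B=o(n)$. Such assertions about all
members of a set are understood to be uniform.

\begin{definition}
A set $\cS\subseteq G^d$ is \emph{large}, with \emph{value} $T$, if every
$g\in\cS$ is good and has $w(g)=T$, and $|\cS|\ge q^{(d-1)n^2-o(n^2)}$.
\end{definition}

A function on $\cS$ with $q^{o(n^2)}$ values is constant on a large subset. By
Corollary~\ref{chains}, only $q^{o(n^2)}$ matrices $L$ satisfy $LT\approx TL$.
Chains and $\partial$ now refer to $T$.

\begin{lemma}\label{hull}
Let $A$ be a subspace of $V$ or $V^*$, and put $A_m=A+TA+\dots+T^mA$. Along a
subsequence there is a subspace $Z\ge A$, the \emph{hull} of $A$, such that:
\begin{enumerate}
\item[(1)] $\partial Z=o(n)$, and $\dim Z\le\dim Z'+o(n)$ whenever $Z'\ge A$ and
$\partial Z'=o(n)$;
\item[(2)] for each $\eta>0$ there is $m$ such that
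$\dim YZ\le(m+1)\dim YA+\eta n+o(n)$ whenever $YT\approx TY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Arrange that $\dim A_m/n$ tends to a limit $\alpha_m$ for each $m$. Take
$Z=A_{m(n)}$, where $m(n)\to\infty$ so slowly that
$\dim Z/n\to\sup_m\alpha_m$. Both parts follow, since $\partial A_m\le n/m$.
\end{proof}

We now show that a large set has many approximate symmetries. Put
$\theta_1=\theta/(2l+1)$.

\begin{proposition}\label{symm}
For each $c>0$ there is $c'>0$ with the following property. Let $\cS$ be large
with value $T$, and let $K\le V$ be spanned by $o(n)$ chains of total length at
most $\theta_1n$. Let $Z$ be a subspace of $V$ or of $V^*$ with
$\partial Z=o(n)$, such that $\dim(Z+K)/K\ge cn$ in $V\oplus V^*$. Then for each
fixed $M$ there are a large $\cS'\subseteq\cS$ and $L_1=1,L_2,\dots,L_M\in G$
such that
\begin{enumerate}
\item[(1)] each $L_i$ fixes $K$ pointwise, and $L_iT\approx TL_i$;
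\item[(2)] for each $g\in\cS'$ and each $i$, $L_i^{-1}gL_i\approx g'$ for some
$g'\in\cS$;
\item[(3)] for $i\ne j$, the map $z\mapsto L_i\cdot z-L_j\cdot z$ has rank at
least $c'n$ on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let the chains spanning $K$ have first vectors $z_\nu$ and lengths $m_\nu$. Let
$\cA$ be the set of conjugates of members of $\cS$ by elements of $G$ that fix
every $z_\nu$. There are $q^{n^2-o(n^2)}$ such elements, and each conjugate
arises at most $|C_G(T)|$ times. So we can choose $\varepsilon\to0$, with
$\varepsilon\ge n^{-1/2}$, such that $\partial Z\le\varepsilon n$ and $\cA$ has
density at least $q^{-\varepsilon n^2}$ in $G^d$. For $a\in\cA$ choose $L_a$,
fixing every $z_\nu$, with $L_a^{-1}aL_a\in\cS$. Put
\[
 c_0=\tfrac12\min(c,l\theta_1),\quad s=\lceil\varepsilon^{1/3}n\rceil,\quad
 k=\lceil\varepsilon^{2/3}n\rceil,\quad m=\lfloor c_0n/(4s)\rfloor .
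\]

\noindent\textbf{The perturbations.} For any $a\in G^d$, let $\Pi_a$ be the span
of the vectors $v_j(a)w(a)^bz_\nu$ with $0\le b<m_\nu$. Its dimension is at most
$l\theta_1n$. Choose $a\in G^d$ uniformly, then a uniform $s\times n$ matrix $E$
with $E\Pi_a=0$, and then independent uniform $n\times s$ matrices
$X_1,\dots,X_M$ with $EX_i=0$. Let $a^{(i)}=a^{1+X_iE}$.

The matrix $1+X_iE$ fixes $\Pi_a$ pointwise, so each vector $v_j(a)w(a)^bz_\nu$
above is unchanged when $a$ is replaced by $a^{(i)}$. In particular
$\Pi_{a^{(i)}}=\Pi_a$, and so $(a^{(i)},E)$ has the same distribution as
$(a,E)$. By Jensen's inequality, all the $a^{(i)}$ lie in $\cA$ with probability
at least $q^{-M\varepsilon n^2}$. In that case the matrices $L_{a^{(i)}}$ agree
on $K$. For $i\ne j$, the pair $(a^{(i)},a^{(j)})$ is distributed as
$(a,a^{1+XE})$, with $X=X_j-X_i$ uniform subject to $EX=0$.

\medskip\noindent\textbf{Genericity.} Fix $a\in\cA$, and put $W=w(a)$ and
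$Z_a=L_a\cdot Z$. We claim that the hypotheses of Lemma~\ref{far} hold for
$a,X,E,Z_a$, except with probability at most $2^{s+1}q^{-kc_0n/4}$. If
$Z\le V^*$, this refers to the action on $V^*$, in which $(X,E)$ is replaced by
$(-E^T,X^T)$.

Suppose first that $Z\le V$. Then $\dim(Z_a+\Pi_a)/\Pi_a\ge c_0n$. This is clear
if $\dim Z\ge2l\theta_1n$. Otherwise $\dim(Z+K)\le\theta n$. A vector of
$Z_a\cap\Pi_a$ has the form $z=\sum v_j(a)u_j$ with $u_j\in L_aK$, and gives the
element $(u_0-z,u_1,\dots,u_{l-1})$ of $R_a\cap(L_a(Z+K))^l$. By (G2) and
Corollary~\ref{chains} this space has dimension $o(n)$. So
$Z_a\cap\Pi_a\lesssim L_aK$, and the inequality follows.

For a non-zero polynomial $f$ of degree less than $m$, the map $f(W)$ has
nullity $o(n)$, and $f(W)Z_a\lesssim Z_a$ because $m\,\partial Z=o(n)$. Hence
$e\mapsto ef(W)|_{Z_a}$ has rank at least $c_0n-o(n)$ on the annihilator of
$\Pi_a$. Lemma~\ref{generic}, with $t=m$ and $b=c_0n/4$, gives (ii). By
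Lemma~\ref{words}(1) and (G1), every non-trivial sum $\sum_jf_j(W)v_j(a)^{-1}$
with $\deg f_j<m$ has nullity $o(n)$. So it has rank at least $n/2$ on $\ker E$,
and Lemma~\ref{generic} with $t=lm$ gives (i).

If $Z\le V^*$ the two applications are interchanged. The rows of $E$ are uniform
in a subspace of codimension at most $l\theta_1n$, which gives (i). The columns
of $X$ are uniform in $\ker E$, and the restriction of $Z_a$ to $\ker E$ has
dimension at least $cn-s\ge c_0n$, which gives (ii). This proves the claim.

\medskip\noindent\textbf{Conclusion.} The probability in the claim is
$o(q^{-M\varepsilon n^2})$. So with probability $q^{-o(n^2)}$ all the $a^{(i)}$
lie in $\cA$, and Lemma~\ref{far} applies to every pair, with
$h=L_{a^{(j)}}L_{a^{(i)}}^{-1}$. For such an outcome put
\[
 g=L_{a^{(1)}}^{-1}a^{(1)}L_{a^{(1)}}\in\cS,\qquad
 L_i=L_{a^{(1)}}^{-1}L_{a^{(i)}} .
\]
Then (3) holds with $c'=c_0/9$, since $k$ and $\partial Z$ are $o(s)$. As
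$a^{(1)}\approx a^{(i)}$, we have
$L_i^{-1}gL_i\approx L_{a^{(i)}}^{-1}a^{(i)}L_{a^{(i)}}\in\cS$, and evaluating
$w$ gives $L_iT\approx TL_i$. Since $a^{(1)}$ is uniform and each $g$ has at
most $|G|$ conjugates, the tuples $g$ that arise form a large set. There are
$q^{o(n^2)}$ possibilities for $(L_1,\dots,L_M)$, so one of them serves for a
large subset.
\end{proof}

\subsection{Linear and Bilinear Relations}\label{sec:rel}

\begin{proposition}\label{linear}
If $\cS$ is large, $\Omega\le V^l$, and $\Omega\lesssim R_g$ for all $g\in\cS$,
then $\dim\Omega=o(n)$.
\end{proposition}

\begin{proof}
Suppose not. Let $\beta_0>0$ be the supremum of $\lim\dim\Omega/n$ over all
sequences $(\cS,\Omega)$ satisfying the hypothesis for which the limit exists.
By a diagonal argument the supremum is attained. Take a sequence attaining it,
with value $T$.

Call $Z\le V$ a \emph{carrier} if $\partial Z=o(n)$ and $\dim(\Omega\cap Z^l)/n$
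is bounded away from zero. Thus $V$ is a carrier. From any carrier $Z_0$ we
construct, along a subsequence, a carrier of dimension at most
$\dim Z_0-\theta_1n+o(n)$. Repeating this boundedly many times gives a
contradiction.

Let $\Omega_0=\Omega\cap Z_0^l$, let $A$ be the sum of its $l$ coordinate
projections, and let $Z$ be the hull of $A$. Then $\Omega_0\le Z^l$ and
$\dim Z\le\dim Z_0+o(n)$. By Corollary~\ref{chains}, $Z$ has a basis of $o(n)$
chains, so (G2) implies $\dim Z>\theta n$. Truncate these chains to obtain
$K\le Z$ of dimension $\lfloor\theta_1n\rfloor$. Apply Proposition~\ref{symm}
with $M=2$, and put $L=L_2$ and $Y=L-1$.

By part (2) of that proposition, $\Omega+L\Omega\lesssim R_g$ for all
$g\in\cS'$. The maximality of $\beta_0$ gives $L\Omega\lesssim\Omega$, and so
$Y\Omega_0\lesssim\Omega\cap(YZ)^l$. By part (3) and Lemma~\ref{hull}(2),
$\dim YA/n$ is bounded away from zero, and hence so is $\dim Y\Omega_0/n$. By
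part (1), $\partial(YZ)=o(n)$ and $YK=0$. So $YZ$ is the required carrier.
\end{proof}

Let $\A=(V\oplus V^*)^l$, regarded as an $\F_p$-space of dimension $N$. Write
its points as $y=(x_j,e_j)_j$, and put
$\langle y,y'\rangle=\Tr\sum_j(e_jx_j'+e_j'x_j)$, where $\Tr$ is the trace from
$\F_q$ to $\F_p$. Define
\[
 \Lambda_g=\{(v_j^{-1}x,\ ev_j)_j:\ x\in V,\ e\in V^*\}.
\]
Then $\Lambda_g^\perp$ is the direct sum of $R_g$ and its analogue for $V^*$.
Ranks and dimensions in $\A$ are taken over $\F_p$.

\begin{corollary}\label{rigid}
For each $\beta>0$ there is $\rho=\rho(\beta)>0$ such that the following holds
for large $n$. For every $T$, and every $\F_p$-subspace $\Omega\le\A$ of
dimension at least $\beta n$, at most $q^{(d-1-\rho)n^2}$ good tuples $g$
satisfy $w(g)=T$ and $\dim(\Omega+\Lambda_g^\perp)/\Lambda_g^\perp\le\rho n$.
\end{corollary}

\begin{proof}
Counterexamples with $\rho\to0$ would give a large set on which
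$\Omega\lesssim\Lambda_g^\perp$. Apply Proposition~\ref{linear}, and its
analogue for $V^*$, to the $\F_q$-spans of the two projections of $\Omega$.
\end{proof}

Let $B=(B_{ij})$ be an $\F_p$-linear map on $\A$, with blocks $B_{ij}$ acting on
$V\oplus V^*$. Say that $B$ \emph{vanishes on} $\cS$ if
$B\Lambda_g\lesssim\Lambda_g^\perp$ for all $g\in\cS$. Equivalently,
$\sum_{i,j}v_iB_{ij}v_j^{-1}\approx0$ on $V\oplus V^*$.

\begin{lemma}\label{compact}
For each $\beta>0$ there is $M$ such that, if $B_1,\dots,B_M$ vanish on a large
set, then for large $n$ we have $\rk(B_i-B_j)\le\beta n$ for some $i\ne j$.
\end{lemma}

\begin{proof}
Put $\rho=\rho(\beta/2)$ and $\rho'=\rho(\rho/3)$, and fix an integer
$t>2l\rho/\rho'$. Suppose that $t$ of the maps have all their non-trivial
$\F_p$-combinations $B$ of rank greater than $\beta n/2$. Apply
Corollary~\ref{rigid} to each $(\ker B)^\perp$. For a large set of $g$, every
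such $B$ then has $\dim B\Lambda_g>\rho n$. By Lemma~\ref{generic} over $\F_p$,
there are $\lfloor\rho n/(2t)\rfloor$ points of $\Lambda_g$ whose images under
the $t$ maps are independent. These images span a space
$\Omega\lesssim\Lambda_g^\perp$ of dimension at least $\rho n/3$. There are at
most $q^{l\rho n^2/t}\le q^{\rho'n^2/2}$ choices for the points, so this
contradicts Corollary~\ref{rigid}.

A maximal subfamily with the above rank property therefore has fewer than $t$
members. Each $B_i$ is within rank $\beta n/2$ of its span, so we may take
$M=p^t$.
\end{proof}

\begin{proposition}\label{bilinear}
Suppose that $B$ vanishes on a large set $\cS$ with value $T$. Then there is
$(c_{ij})\in\cN$ such that $B_{ij}|_V\approx c_{ij}(T)$, as maps
$V\to V\oplus V^*$. The analogous statement holds for $B_{ij}|_{V^*}$.
\end{proposition}

\begin{proof}
Let $C$ be the component $V\to V$ or $V\to V^*$ of some $B_{ij}$, and let $K$ be
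the span of a chain of length at most $\theta_1n$. We claim that $CK\lesssim K$.

If not, let $A$ be the $\F_q$-span of $CK$ and let $Z$ be its hull. Along a
subsequence $\dim(Z+K)/K\ge cn$, with $c>0$. Take $c'$ from
Proposition~\ref{symm}, then $m$ from Lemma~\ref{hull} with $\eta=c'/2$, and
then $M$ from Lemma~\ref{compact} with $\beta=c'/(4m+4)$. Let $\cS'$ and
$L_1,\dots,L_M$ be given by Proposition~\ref{symm}, with $G$ acting diagonally
on $\A$. All the maps $L_aBL_a^{-1}$ vanish on $\cS'$, so two of them, with
indices $a\ne b$, differ in rank by at most $\beta n$. Let
$Yz=L_a\cdot z-L_b\cdot z$. Since $L_a$ and $L_b$ fix $K$ pointwise,
$\dim YA\le\beta n$. Hence $\dim YZ\le3c'n/4+o(n)$, contrary to
Proposition~\ref{symm}(3). This proves the claim.

The claim holds for every sequence of chains, and so it holds uniformly. Fix
$0<\eta\le\theta_1$ and put $D=\lfloor\eta n\rfloor$. For large $n$ and every
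$x\in V$, there are then polynomials $a$ and $b\ne0$ of degree less than $D$
with $C\,b(T)x=a(T)x$. (If $C$ maps to $V^*$ we can take $a=0$.) As $\eta$ is
arbitrary, this is also true for some $D=o(n)$. One pair $(a,b)$ serves for a
proportion at least $q^{-2D}$ of the vectors $x$, and for this pair
$C\,b(T)\approx a(T)$.

Passing to a common denominator, we find polynomials $a_{ij}$ and $b\neq0$ of
degree $o(n)$ with $B_{ij}|_V\,b(T)\approx a_{ij}(T)$. Take $g\in\cS$ and
consider the equations
\[
 b(T)z_j=v_j^{-1}x\quad(0\le j<l),\qquad\sum_{i,j}v_ia_{ij}(T)z_j=0
\]
in $(z_j,x)\in V^{l+1}$. The first $l$ of them have a solution space of
dimension at least $n$. On this space the last expression differs from
$\sum v_iB_{ij}v_j^{-1}x$ by a map of rank $o(n)$. So the whole system has
nullity at least $n-o(n)$. By (G1) its matrix is not invertible over $\D$.
Eliminating the $z_j$, this says that $(c_{ij})=(a_{ij}/b)$ lies in $\cN$.
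Finally $b(T)$ has nullity $o(n)$, so $B_{ij}|_V\approx c_{ij}(T)$. The
statement for $V^*$ follows by symmetry.
\end{proof}

\subsection{The Limiting Distribution}\label{sec:limit}

Now let $g$ be distributed as in Theorem~\ref{main}, and put
$P(T)=\Pp(w(g)=T)$. Let $x\in V$ and $e\in V^*$ be uniform and independent of
each other and of $g$. Let $\mu$ be the distribution of
$\big(w(g),(v_j^{-1}x,ev_j)_j\big)$ on $G\times\A$. For $c=(c_{ij})\in\cN$ put
$Q_c(y)=\Tr\sum_{i,j}e_ic_{ij}(T)x_j$, and let $\cV_T$ be the common zero set of
these forms.

\begin{proposition}\label{joint}
For some $c_*>0$,
\[
 \sum_{T,y}\Big|\mu(T,y)-P(T)\frac{|\cN|}{|\A|}1_{\cV_T}(y)\Big|=O(e^{-c_*n}).
\]
\end{proposition}

\begin{proof}
Call $T$ \emph{typical} if $\Pp(w(g)=T,\ g\text{ good})\ge q^{-n}/|G|$.
Prescribing the determinants is an event of probability $(q-1)^{-d}$ in $G^d$.
So by Lemma~\ref{good}, outside an event of exponentially small probability,
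$g$ is good and $w(g)$ is typical. For typical $T$ and $c\ne0$, some
$c_{ij}(T)$ has rank at least $n/2$, by (G1). Hence $\rk B_{Q_c}\ge n/2$, and
$\cV_T$ has density
\[
 |\cN|^{-1}\sum_c\E_\A\psi(Q_c)=|\cN|^{-1}\big(1+O(q^{-n/2})\big).
\]
It therefore suffices to verify the hypotheses of Theorem~\ref{criterion} for
$\Lambda=\Lambda_g$ and $\cQ=\{Q_c\}$, where $g$ is conditioned to be good with
value $T$, for an arbitrary sequence of typical $T$. Under this conditioning $g$
is uniform on a set of at least $q^{(d-1)n^2-O(n)}$ tuples, and this set is
invariant under conjugation by $C_G(T)$. The forms $Q_c$ vanish on $\Lambda_g$
by the definition of $\cN$ and Lemma~\ref{words}(2).

Hypothesis (a) follows from Corollary~\ref{rigid}. For (b), it suffices by
symmetry to bound $\Pp(z\in R_g)$ for a non-zero $z=(z_j)\in V^l$. If the
$T$-invariant subspace generated by the $z_j$ has dimension at most $\theta n$,
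this probability is zero by (G2). Otherwise $\Omega=\F_q[T]z$ has dimension at
least $\theta n/l$. The generators of this cyclic module are the images of $z$
under units of $\F_q[T]$, so they are all equally likely to lie in $R_g$. Their
proportion in $\Omega$ is at least $\prod_f(1-q^{-\deg f})\ge(en)^{-2}$, where
$f$ runs over the monic irreducible polynomials of degree at most $n$. Thus
\[
 \Pp(z\in R_g)\le(en)^2\,\E\,\frac{|\Omega\cap R_g|}{|\Omega|},
\]
which is exponentially small by Corollary~\ref{rigid}.

If (c) failed for every $c_2$, then along a subsequence there would be a
symmetric $B$ that vanishes on a large set and has $\rk(B-B_{Q_c})>c_1N/2$ for
all $c$. By Proposition~\ref{bilinear}, its components $V^l\to V^{*l}$ and
$V^{*l}\to V^l$ have rank $o(n)$, and its component $V^l\to V^l$ is
$\approx(c_{ij}(T))$ for some $c\in\cN$. The remaining component is the adjoint
of this last one. So $B\approx B_{Q_c}$, a contradiction.
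\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal B$ be the set of $(T,y)\in G\times\A$ such that
\[
 e_ix_j=0\ \text{ for all }i,j,\qquad e_iT^{\pm1}x_j=0\ \text{ for all }i\ne j .
\]
By Lemma~\ref{words}(2), these conditions imply $y\in\cV_T$. Put
$h_y=1+\sum_j\epsilon_jx_je_j$. The map $(T,y)\mapsto(Th_y,y)$ permutes
$\mathcal B$.

This permutation preserves $\mu$. Indeed, suppose that $(g,x,e)$ gives the point
$(T,y)\in\mathcal B$. Then $ex=0$, so $g^{1+xe}$ has the same determinants as
$g$. By \eqref{perturb} and the remark following it, $(g^{1+xe},x,e)$ gives the
point $(Th_y,y)$. Moreover $(g,x,e)\mapsto(g^{1+xe},x,e)$ is injective, so it
permutes the preimage of $\mathcal B$.

Put $D(T,y)=|P(T)-P(Th_y)|$ on $\mathcal B$, and $D=0$ elsewhere. By the
invariance just proved and Proposition~\ref{joint},
\begin{equation}\label{Dsmall}
 \sum_T\E_{y\in\A}D(T,y)=O(e^{-c_*n}).
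\end{equation}

Now fix $T$ and a transvection $\tau=1+ue_0$, so that $e_0u=0$. Choose
$e_1,\dots,e_{l-1}$ and $x_0,\dots,x_{l-1}$ uniformly, giving a point $y$. Let
$y'$ be obtained from $y$ by replacing $x_0$ with $x_0-u$. With probability at
least $q^{-3l-3l^2}$ we have
\[
 e_iT^au=0\ \ (i\ge1),\qquad e_iT^ax_j=0\ \ (\text{all }i,j),
 \qquad\text{for }a=-1,0,1 .
\]
In that case $(T,y)$ and $(T\tau,y')$ both lie in $\mathcal B$, and
$T\tau h_{y'}=Th_y$ because $\epsilon_0=1$. Hence
\[
 |P(T)-P(T\tau)|\le q^{3l+3l^2}\,\E\big(D(T,y)+D(T\tau,y')\big).
\]
Sum this over $T$. The function $\delta(h)=\sum_T|P(T)-P(Th)|$ is invariant
under conjugation by $G$, so it takes the same value on all transvections. If
$u$ and $e_0$ are now chosen uniformly, they define a transvection with
probability at least $1/(2q)$, and both $y$ and $y'$ are uniform on $\A$. So
\eqref{Dsmall} gives $\delta(\tau)=O(e^{-c_*n})$.

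Finally $\delta(hh')\le\delta(h)+\delta(h')$, and every $h\in\SL(n,q)$ is a
product of $O(n^2)$ transvections. Thus $\delta(h)=O(n^2e^{-c_*n})$ for all such
$h$. Averaging over $h$ shows that $P$ is within this distance of the uniform
distribution on its coset.
\end{proof}

\subsection{Cyclic Matrices and Maximal Reducible Groups}\label{sec:cyc}

\begin{proof}[Proof of Corollary~\ref{cyc}]
Part (3) is immediate. For (1) we check, by Wall's method, that every coset of
$\SL(n,q)$ has the limiting proportion \eqref{wall}; compare \cite{Br}. Let
$\lambda$ be a non-trivial character of $\F_q^*$. For a monic irreducible
$f\ne t$ of degree $i$ put $z_f=\lambda((-1)^if(0))(u/q)^i$. The cyclic matrices
with characteristic polynomial $f^j$ form one class, with centraliser of order
$q^{ij}(1-q^{-i})$. Hence
\[
 \sum_{n\ge0}\frac{u^n}{|\GL(n,q)|}\sum_{A\text{ cyclic}}\lambda(\det A)
 =\prod_f\frac1{1-z_f}\cdot\prod_f\Big(1+\frac{z_f}{q^{\deg f}-1}\Big).
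\]
The first product is $1$, because the constant terms of the monic polynomials of
any positive degree are equidistributed. The second converges for $|u|<q$. So
the coefficients decay exponentially, and each coset has the same proportion of
cyclic matrices as $\GL(n,q)$, up to an exponentially small error.

For (2), $\F_{q^n}$ has $(q^n-1)/(q-1)+O(q^{n/2})$ elements of degree $n$ with a
given non-zero norm. Each Galois orbit of these corresponds to a conjugacy class
that occupies a proportion $(q-1)/(q^n-1)$ of the coset. Both parts now follow
from Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{parabolic}]
We may assume that $r\le\theta(n-r)$. Write
\[
 g_i=\begin{pmatrix}g_i'&C_i\\0&g_i''\end{pmatrix},\qquad
 w(g)=\begin{pmatrix}W'&C\\0&W''\end{pmatrix},
\]
where $g_i'$ acts on $U$. For fixed $g'$ and $g''$, the block $C$ is a linear
function of $(C_1,\dots,C_d)$. We claim that this function is surjective if
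$g''$ is good.

Start from the tuple with all $C_i=0$, and let
$\tau=\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$. Conjugating by
$\tau$ shows that the image contains $W'Y-YW''$. By \eqref{perturb} it also
contains $W'\sum_j\epsilon_jv_j(g')^{-1}Yv_j(g'')$. So if the functional
$C\mapsto\mathrm{tr}(AC)$ vanishes on the image, where $A\colon U\to V/U$, then
\[
 AW'=W''A,\qquad\sum_j\epsilon_jv_j(g'')AW'v_j(g')^{-1}=0 .
\]
For $u\in U$, the tuple $(\epsilon_jAW'v_j(g')^{-1}u)_j$ therefore lies in
$R_{g''}$. Its $l$ components lie in the $W''$-invariant space $\im A$, which
has dimension at most $r$. By (G2) they are all zero. Taking $j=0$ gives $A=0$,
which proves the claim.

By Lemma~\ref{good}, $w(g)$ is thus within $O(e^{-cn})$ of a matrix whose blocks
$W'$, $W''$ and $C$ are independent, with $C$ uniform. The determinants of $W'$
and $W''$ are uniform on $\Delta_w$. The result follows on conditioning on the
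determinants of the $g_i'$ and $g_i''$, and applying Theorem~\ref{main} in
dimensions $r$ and $n-r$.
\end{proof}

\end{document}
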